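\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pD}{{}^{p}\!D}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Lin}{Lin}
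\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\relint}{relint}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Exponential points on perfectly rotund products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\C^n$ and $W\subset(\C^*)^n$ be algebraic varieties. We prove Zilber's Exponential-Algebraic Closedness conjecture for $X\times W$ whenever this product is perfectly rotund, with no further condition on either factor. The proof also allows $W$ to vary algebraically over $X$. It follows that, for every rotund product of dimension $n$, the set $\exp(X)$ meets $cW$ for all $c$ outside a countable union of complex submanifolds of positive codimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T^n=(\C^*)^n$, and let $V\subset\C^n\times\T^n$ be an irreducible closed subvariety, with coordinates $(z,w)$. An \textit{exponential point} of $V$ is a point with $w=\exp z$. For $b\in\Z^n$ write $z_b=\sum b_iz_i$ and $w^b=\prod w_i^{b_i}$. For a subgroup $\Lambda\subset\Z^n$, let $V_\Lambda$ be the closure of the image of $V$ under the functions $z_b,w^b$, where $b$ runs over a basis of $\Lambda$. One calls $V$ \textit{free} if no $z_b$ or $w^b$ with $b\ne0$ is constant on $V$, and \textit{rotund} if $\dim V_\Lambda\ge\rk\Lambda$ for all $\Lambda$. Zilber's Exponential-Algebraic Closedness conjecture \cite{Zi} says that every free rotund variety has an exponential point. By a theorem of Bays and Kirby \cite{BK}, it implies that the complex exponential field is quasiminimal. See \cite{AG} for a survey.

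Let $X$ be the closure of the projection of $V$ to $\C^n$. Brownawell and Masser \cite{BM} proved the conjecture when $X=\C^n$ (see also \cite{AKM}), and Mantova and Masser \cite{MM} proved it when $X$ is a curve. Between these extremes, the main result is the following theorem of Gallinaro on products.

\begin{thm}[{\cite{Ga}}]\label{thm:gallinaro}
If $X\subset\C^n$ is a linear subspace and $X\times W$ is free and rotund, then $X\times W$ has an exponential point.
\end{thm}

In this paper $X$ is an arbitrary variety. We call $V$ \textit{perfectly rotund} if $\dim V=n$ and $\dim V_\Lambda>\rk\Lambda$ whenever $0<\rk\Lambda<n$. Thus the system $w=\exp z$ on $V$ has as many equations as unknowns, while each proper subsystem has more unknowns than equations. These are the indecomposable instances of the conjecture: they correspond to the simple exponentially algebraic extensions of exponential fields \cite[Proposition 5.6]{Ki1}.

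\begin{thm}\label{thm:intro}
Let $X\subset\C^n$ and $W\subset\T^n$ be subvarieties such that $X\times W$ is free and perfectly rotund. Then the exponential points are Zariski dense in $X\times W$.
\end{thm}

Theorem~\ref{thm:main} is a more general statement, in which the coefficients of $W$ are algebraic functions on $X$. For $n\ge2$, freeness follows from perfect rotundity.

The proof has three parts. We first give the coordinates different rates of growth, so that a weighted cone of $X$ at infinity is rotund with respect to a matching degeneration of $W$ (Proposition~\ref{prop:cone}). We then use Artin vanishing to show that the real part of this cone meets the tropical variety of the degeneration, stably under translation (Proposition~\ref{prop:meet}). Finally we lift the tropical intersection, one rate of growth at a time. Monge--Amp\`ere estimates give many points at which the equations hold up to an exponentially small error, and an auxiliary polynomial shows that Newton's method converges at almost all of them.

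As an application, we describe the possible failures for an arbitrary rotund product of dimension $n$: the translates of $W$ that miss $\exp(X)$ lie in a countable union of complex submanifolds of positive codimension (Corollary~\ref{cor:translates}).

We do not prove the whole conjecture, and two cases remain. The first is that of a variety with $\dim V_\Lambda=\rk\Lambda$ for an intermediate $\Lambda$. Such a variety has a subsystem with isolated solutions, and one must then rule out arithmetic coincidences at these solutions. The results quoted above allow such subsystems, so they are not special cases of ours. The second case is that of varieties which are not fibrewise rotund (Definition~\ref{defn:fibrewise}). These come from iterated exponentials, as in $\exp(e^z)+\exp(e^{iz})=1$.

\subsection*{Roadmap} Section~\ref{sec:prelim} collects what we need about Ax's theorem, tropical varieties, weighted limits and Monge--Amp\`ere measures. Section~\ref{sec:proof} contains the three parts of the proof and the application.

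\subsection*{Notation and Conventions}
\begin{conv}
Varieties are irreducible unless stated otherwise. We identify the tangent spaces of $\T^n$ with $\C^n$ by means of the forms $dw_i/w_i$. The group $\mathrm{GL}_n(\Z)$ acts on $\C^n$ and $\T^n$, compatibly with $\exp$.
\end{conv}

\begin{nota}
Put $\Log w=(\log|w_i|)_i$ and $\omega_i=dw_i/w_i-dz_i$. The tropical variety $\Sigma(W)$ of $W\subset\T^n$ is the limit of $\rho^{-1}\Log W$ as $\rho\to\infty$. It is the support of a rational fan of pure dimension $\dim W$, whose maximal cones we call \textit{facets}. The set $\Log W$ lies within bounded distance of $\Sigma(W)$, as one sees from a tropical basis. See \cite{MS}. For a cone $\sigma$, let $A_\sigma$ be a matrix whose rows form a basis of $\sigma^\perp\cap\Z^n$.
\end{nota}

\section{Preliminaries}\label{sec:prelim}

\subsection{Ax's theorem}
Let $L/F$ be a finitely generated field extension in characteristic zero, and let $z_i\in L$ and $w_i\in L^*$ for $1\le i\le m$. An $F$-derivation $\partial$ of $L$ is \textit{exponential} if $\partial w_i=w_i\partial z_i$ for all $i$. For $\Lambda\subset\Z^m$ put
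$$\delta(\Lambda)=\td_FF(z_b,w^b:b\in\Lambda)-\rk\Lambda .$$

\begin{lem}\label{lem:ax}
Let $r$ be the dimension over $L$ of the space of exponential derivations, and let $\Lambda_0$ be the group of those $b$ for which they all kill $z_b$. Then
$$\delta(\Lambda_0)\le\td_FL-m-r.$$
In particular, the $\omega_i$ are linearly independent in $\Omega_{L/F}$ if and only if $\delta(\Lambda)\ge0$ for all $\Lambda$.
\end{lem}
\begin{proof}
Let $C$ be the field of common constants of the exponential derivations, and let $r_1$ be the rank of the matrix $(\partial z_i)$. Ax's theorem \cite[Theorem 3]{Ax} says that $\td_CC(z,w)\ge m-\rk\Lambda_0+r_1$. There are $r-r_1$ independent derivations of $L$ over $C(z,w)$, so $\td_CL\ge m-\rk\Lambda_0+r$. Since $C$ contains $z_b$ and $w^b$ for $b\in\Lambda_0$, the inequality follows. If $\delta\ge0$, it gives $r\le\td_FL-m$, which means that the $\omega_i$ are independent. The converse is clear.
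\end{proof}

The last assertion is well known; see for instance \cite{Ki2}.

\subsection{Transversality}
Let $W\subset\T^n$ have codimension $d$, and let $N_w$ be its conormal space at a smooth point $w$. For very general $w$ and every subgroup $\Lambda$, we have $\dim W_\Lambda=\rk\Lambda-\dim(N_w\cap\Lambda_\C)$. Let $\cP(W)$ be the span of the lines $\bigwedge^dN_w$. We regard its elements as constant $d$-forms on $\C^n$.

\begin{defn}
A possibly reducible $X\subset\C^n$ of pure dimension $d$ is \textit{transversal} to $W$ if some element of $\cP(W)$ does not vanish identically on $X$. Equivalently, $T_zX+T_wW=\C^n$ for some smooth points $z$ and $w$.
\end{defn}

For linear $X$, a version of the following criterion is used in \cite{Ga}.

\begin{lem}\label{lem:facets}
\begin{enumerate}
\item For each facet $\sigma$ of $\Sigma(W)$, the space $\Lin(\sigma)_\C$ is a limit of tangent spaces of $W$. The lines $\bigwedge^d\sigma^\perp$ span $\cP(W)$.
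\item A variety $X$ of dimension $d$ is transversal to $W$ if and only if $X\times W$ is rotund, if and only if $A_\sigma\colon X\to\C^d$ is dominant for some facet $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
The initial degeneration of $W$ at a general point of $\sigma$ is a limit of translates of $W$, and is supported on cosets of the subtorus with Lie algebra $\Lin(\sigma)_\C$. This gives the first assertion. For the second, put $p=n-d$. By duality it suffices to show that an invariant $p$-form $\beta$ on $\T^n$ which vanishes on all facets vanishes on $W$. Take a normal crossing compactification of the smooth locus of $W$. At a point where $p$ boundary divisors meet, the vectors of pole orders of $w$ span a cone contained in $\Sigma(W)$. Hence all $p$-fold residues of $\beta$ vanish, and its cohomology class has weight less than $2p$. But this class comes from $H^p(\T^n)$, which is pure of weight $2p$, so it is zero. A logarithmic form with zero class is zero \cite{De}. This proves (1). Part (2) follows from (1) and Lemma~\ref{lem:ax}.
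\end{proof}

\subsection{Weighted limits}
Let $\lambda\in\Q^n$. Group the coordinates into \textit{levels} $1,\dots,k$ on which $\lambda$ is constant, in increasing order of weight. Let $W_{\le j}$ be the closure of the projection of $W$ to the first $j$ levels, and let $W_j$ be a component of a very general fibre of $W_{\le j}\to W_{\le j-1}$. Put $W_\lambda=\prod_jW_j$. The set $\Sigma(W_j)$ is the tropical variety of the generic fibre, so neither it nor $\cP(W_j)$ depends on the choices.

Give $dz_I$ the weight $\lambda_I=\sum_{i\in I}\lambda_i$. Let $\mathrm{wt}_\lambda\cP(W)$ be the largest weight occurring in $\cP(W)$, and let $\ini_\lambda\cP(W)$ be the projection of $\cP(W)$ to that weight.

\begin{lem}\label{lem:initial}
We have $\ini_\lambda\cP(W)=\cP(W_\lambda)$.
\end{lem}
\begin{proof}
For very general $w$, the covectors in $N_w$ supported on the first $j$ levels form the conormal space of $W_{\le j}$. Their components of level $j$ form the conormal space of the fibre through $w$. So the top-weight part of $\bigwedge^dN_w$ is $\nu_1\wedge\dots\wedge\nu_k$, where $\nu_j$ is the top exterior power of the latter space, and $\nu_j$ depends only on the first $j$ levels of $w$. Take the span while moving level $k$ in its fibre, then level $k-1$, and so on.
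\end{proof}

Let $\K$ be the field of Puiseux series in $1/R$ over $\C$, with $\deg R=1$. For $Z\subset\K^n$ of pure dimension $d$, let $Z_\lambda\subset\C^n$ be the set of limits, as $R\to\infty$, of the bounded points of $R^{-\lambda}Z$. Here $R^{-\lambda}$ multiplies $z_i$ by $R^{-\lambda_i}$. We also apply this to complex varieties, by extending scalars.

\begin{defn}
A pair $(g,\lambda)\in\mathrm{GL}_n(\Z)\times\Q^n$ is \textit{good} for $Z$ if $(gZ)_\lambda$ is transversal to $(gW)_\lambda$.
\end{defn}

\begin{lem}\label{lem:polyhedral}
The set $Z_\lambda$ is empty or algebraic of pure dimension $d$, and $Z_{\lambda+\eps\mu}=(Z_\lambda)_\mu$ for small $\eps>0$. There is a finite rational arrangement of affine hyperplanes, independent of $g$, such that the $\lambda$ with $(g,\lambda)$ good form a union of closed faces.
\end{lem}
\begin{proof}
The set $Z_\lambda$ is the affine part of the support of the cycle whose Chow form is the initial form of the Chow form of $\overline Z$; cf.\ \cite{KSZ}. This gives the first sentence. The coefficients of the Chow forms of all $g\overline Z$ lie in one finite-dimensional $\C$-subspace of $\K$, on which $\deg$ takes finitely many values. Hence there is one arrangement on whose open faces all the sets $(gZ)_\lambda$ and all the spaces $\ini_\lambda\cP(gW)$ are constant. Finally, if a constant $d$-form vanishes on $Z_\lambda$, then its top part for $\mu$ vanishes on $(Z_\lambda)_\mu$, by convergence of integration currents. So $\lambda$ is good whenever $\lambda+\eps\mu$ is good for all small $\eps>0$.
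\end{proof}

\subsection{Monge--Amp\`ere estimates}
We write $dd^c=\frac i\pi\partial\bar\partial$, and ``psh'' for plurisubharmonic. For products of the currents $dd^c\psi$ with $\psi$ continuous and psh, see \cite{BT} and \cite[Chapter III]{Dem}. We need the Chern--Levine--Nirenberg inequalities with constants that do not depend on the space.

\begin{lem}\label{lem:cln}
Let $M$ be a complex space of pure dimension $q$, and let $\varrho\ge0$ be a continuous psh function with $\{\varrho\le1\}$ compact. Let $\varphi,\psi_i,\psi_i'$ be continuous psh functions with $\varphi\le0$ and $|\psi_i|,|\psi_i'|\le1$. Let $\chi$ be supported in $\{\varrho<1/2\}$ and be a difference of two continuous psh functions bounded by $1$. Then, with $C$ depending only on $q$,
\begin{gather}
\int_{\varrho\le1/2}|\varphi|\bigwedge_{i=1}^q dd^c\psi_i\le C\int_{\varrho\le1}|\varphi|\,(dd^c\varrho)^q,\label{eq:cln}\\
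\Big|\int\chi\Big(\bigwedge_{i=1}^q dd^c\psi_i-\bigwedge_{i=1}^q dd^c\psi'_i\Big)\Big|\le C\max_i\|\psi_i-\psi_i'\|_\infty\int_{\varrho\le1}(dd^c\varrho)^q.\label{eq:lip}
\end{gather}
\end{lem}
\begin{proof}
Given $a<b\le1$, take $B$ large in terms of $b-a$ and put $\ell=B(\varrho-\frac{a+b}2)$. Then $\max(\psi_i,\ell)$ equals $\psi_i$ near $\{\varrho\le a\}$, and $\gamma=\max(\psi_i,\ell)-\ell\ge0$ has compact support in $\{\varrho<b\}$. For a closed positive current $S$ of bidimension $(1,1)$ we have $\int|\varphi|\,dd^c\gamma\wedge S=-\int\gamma\,dd^c\varphi\wedge S\le0$. So we may replace a factor $dd^c\psi_i$ by $B\,dd^c\varrho$, at the cost of enlarging the domain from $\{\varrho\le a\}$ to $\{\varrho\le b\}$. Doing this $q$ times gives \eqref{eq:cln}. For \eqref{eq:lip}, exchange one factor at a time, move $dd^c$ onto $\chi$, and apply \eqref{eq:cln} with $\varphi=-1$.
\end{proof}

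Differences of bounded psh functions are closed under products, with controlled bounds, because the square of a non-negative psh function is psh.

\section{Proof of main results}\label{sec:proof}

\begin{defn}\label{defn:fibrewise}
Let $V\subset\C^n\times\T^n$ be a variety, $X$ the closure of its projection to $\C^n$, and $W$ a component of a very general fibre of $V\to X$. We call $V$ \textit{fibrewise rotund} if $X\times W$ is rotund. Equivalently, in the function field of $V$,
$$\td_\C\C(z_b:b\in\Lambda)+\td_{\C(z)}\C(z)(w^b:b\in\Lambda)\ge\rk\Lambda\quad\text{for all }\Lambda .$$
\end{defn}

A rotund product is fibrewise rotund, so Theorem~\ref{thm:intro} is a special case of the following.

\begin{thm}\label{thm:main}
If $V$ is free, perfectly rotund and fibrewise rotund, then its exponential points are Zariski dense.
\end{thm}

\begin{ex}
Let $Q_1,\dots,Q_d\in\C[t_1,\dots,t_d]$ be linearly independent over $\Q$ modulo polynomials of degree at most one. Assume that for each proper non-empty $I\subset\{1,\dots,d\}$, some $Q_i$ with $i\in I$ involves a variable outside $I$. Assume also that there is no non-zero $v\in\Q^d$ for which all the derivatives $\partial_vQ_i$ are constant. Then the solutions of
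$$e^{t_i}+e^{Q_i(t)}=1\qquad(1\le i\le d)$$
are Zariski dense in $\C^d$.

Indeed, here $X$ is the graph of $Q$ and $W$ is a product of $d$ lines. Thus $N_w=\bigoplus N_i$, where $N_i$ is a moving line in a plane $E_i$. We must check that $\dim X_\Lambda>\dim(N_w\cap\Lambda_\C)$ when $0<\rk\Lambda<2d$. Let $I$ be the support of $N_w\cap\Lambda_\C$, put $E_I=\bigoplus_IE_i$, and let $c$ be the codimension of $\Lambda_\C\cap E_I$ in $E_I$. Differentiating a general element of $N_w\cap\Lambda_\C$ with respect to $w$ shows that $\bigoplus_IN_i$ surjects onto $E_I/(\Lambda_\C\cap E_I)$. So $\dim(N_w\cap\Lambda_\C)=|I|-c$, while $\dim X_\Lambda\ge\dim X_{E_I}-c$. The three assumptions give the strict inequality when $I$ is empty, proper and everything, respectively.
\end{ex}

\subsection{A transversal cone at infinity}
The ordinary asymptotic cone of $X$ need not be transversal to $W$. We show that a weighted one is. The blocks in the statement are needed only for the induction. Step 2 below uses the principle that a curve going to infinity produces a stabilizer, as in \cite{PS}.

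\begin{prop}\label{prop:cone}
Let $X\subset\C^n$ be a variety of dimension $d\ge1$ transversal to $W$. Suppose that $W$ is a product along a partition of the coordinates into blocks. Then there is a good pair $(g,\lambda)$ for $X$ with $g$ block-diagonal and all $\lambda_i>0$.
\end{prop}
\begin{proof}
Let $L$ be the largest linear subspace with $X+L=X$. We use induction on $d-\dim L$. All matrices $g$ below are block-diagonal. Given $\lambda$, a \textit{cell} is the intersection of a block with a level; thus $W_\lambda$ is a product along the cells.

Choose a facet $\sigma$ with $A_\sigma|_X$ dominant. For suitable integers $0<a_1<\dots<a_d$ there is a smooth point $p\in X(\K)$ at which $A_\sigma|_X$ is \'etale and $A_\sigma p=(R^{a_1},\dots,R^{a_d})$. Put $Z=X-p$ and $H=T_pX$.

\smallskip
\textit{Step 1: there is a good pair for $Z$.} Let $\tau$ be a Pl\"ucker vector of $H$, and put
$$\Phi(g,\lambda)=\mathrm{wt}_\lambda\cP(gW)+\max_I\big(\deg(g\tau)_I-\lambda_I\big).$$
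If $\alpha$ spans $\bigwedge^d\sigma^\perp$, then $\Phi\ge\deg\langle\alpha,\tau\rangle>-\infty$. As $g$ varies, $\Phi(g,\cdot)$ runs through finitely many rational piecewise linear functions. So $\Phi$ attains its minimum, say at $(1,\lambda)$ after a change of coordinates.

Suppose that the linear space $H_\lambda$ is not transversal to $W_\lambda$. Let $S$ be the torus that scales the cells, and let $N$ be a very general conormal space of $W_\lambda$. Since $N$ is $S$-invariant, no $sH_\lambda$ with $s\in S$ is transversal either. By Lemma~\ref{lem:facets}, for each $s$ there is a rational space of covectors $\Lambda$ such that the rank of $s\Lambda$ on $H_\lambda$ is less than $\dim(N\cap s\Lambda)=\dim(N\cap\Lambda)$. By countability, one $\Lambda$ works for all $s$. Let $\Lambda_0$ be the limit of $s\Lambda$ along a general one-parameter subgroup. It is rational, and it is a direct sum along the cells. By semicontinuity its rank on $H_\lambda$ is less than $\dim(N\cap\Lambda_0)$.

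Change bases inside the cells so that $\Lambda_0$ is spanned by coordinates; this does not affect $\Phi$. Now lower the weights of those coordinates by a small $\eps$. The first term of $\Phi$ drops by $\eps\dim(N\cap\Lambda_0)$, and the second grows by $\eps$ times the rank of $\Lambda_0$ on $H_\lambda$. This contradicts minimality.

So $\lambda$ is good for $H$. If we subtract a large constant from all the weights, the limit of $Z$ contains $H_\lambda$, by the implicit function theorem. The resulting pair is good for $Z$.

\smallskip
\textit{Step 2: raising the weights.} Put $p'=R\,dp/dR$ and
$$\Psi(g,\lambda)=\min_{\ell\in L\otimes\K}\ \max_i\big(\deg(g(p'-\ell))_i-\lambda_i\big)\in\Q\cup\{-\infty\}.$$
This is the weighted degree of $p'\wedge\bigwedge^{\dim L}L$ minus that of $\bigwedge^{\dim L}L$, so again only finitely many piecewise linear functions of $\lambda$ occur. By Lemma~\ref{lem:polyhedral}, $\max(\Psi,0)$ attains its minimum over the good pairs for $Z$, say at $(1,\lambda)$. Let $\ell$ attain the minimum in the definition of $\Psi=\Psi(1,\lambda)$. We claim that $\Psi\le0$.

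Suppose that $\Psi>0$, and let $u$ be the limit of $R^{-\Psi}R^{-\lambda}(p'-\ell)$. By the choice of $\ell$ we have $u\notin L_\lambda$. For $s\in\C$, let $\vartheta$ be the substitution $R\mapsto R(1+sR^{-\Psi})$ in $\K$. Let $\vartheta_1$ be the termwise $\C$-linear operator given by
$$\vartheta_1(R^a)=\frac{\vartheta(R^a)-R^a}{a}\quad(a\ne0),\qquad\vartheta_1(1)=\log(1+sR^{-\Psi}).$$
Then $\vartheta p-p=\vartheta_1p'$, and $\vartheta_1$ multiplies leading terms by $sR^{-\Psi}$. Let $p+R^\lambda x\in X(\K)$ with $x$ bounded. Since $X$ is defined over $\C$ and is $L$-invariant, it also contains
$$\vartheta(p+R^\lambda x)-\vartheta_1\ell=p+\vartheta_1(p'-\ell)+\vartheta(R^\lambda x)=p+R^\lambda\big(x+su+o(1)\big).$$
Hence $Z_\lambda$, and each of its components, is invariant under $L_\lambda+\C u$. This space has dimension $\dim L+1$. Apply the induction hypothesis to a transversal component of $Z_\lambda$, with $W_\lambda$ in place of $W$ and the cells as blocks. We get a pair $(g',\mu)$ with all $\mu_i>0$. By Lemmas~\ref{lem:initial} and \ref{lem:polyhedral}, the pair $(g',\lambda+\eps\mu)$ is good for $Z$ when $\eps$ is small. It has smaller $\Psi$, which is a contradiction.

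\smallskip
\textit{Step 3: making the weights positive.} Let $I=\{i:\lambda_i\le0\}$. Choose $\eps>0$ smaller than all positive $\lambda_i$, and put $\lambda'_i=\max(\lambda_i,\eps)$. Integrating $p'-\ell$ termwise, apart from the constant term of $\ell$, we see that $p$ lies in $L\otimes\K$ up to an error $O(R^{\lambda'})$. So $X_{\lambda'}$ is a translate of $Z_{\lambda'}$, and it suffices to show that $\lambda'$ is good for $Z$.

Let $X'$ be a transversal component of $Z_\lambda$. Since $Z$ is invariant under $R^\eps L$, the set $Z_{\lambda'}$ contains $\mathrm{pr}_I(L)\times\mathrm{pr}_{I^c}(X')$. Also $W_{\lambda'}=\overline{\mathrm{pr}_I(W)}\times W_+$, where $W_+$ is the product of the factors of $W_\lambda$ of positive weight. General tangent spaces of $\mathrm{pr}_{I^c}(X')$ and $W_+$ span $\C^{I^c}$, because $X'$ is transversal to $W_\lambda$.

Suppose that a covector $\nu\in\sigma^\perp_\C$ is supported on $I$ and vanishes on $L$. Then $\deg\nu(p')\le0$. As $\nu(p')$ is a linear combination of the $a_iR^{a_i}$, this forces $\nu=0$. Thus $\mathrm{pr}_I(L+\Lin(\sigma)_\C)=\C^I$, and by Lemma~\ref{lem:facets}(1) the same holds with a general $T_wW$ in place of $\Lin(\sigma)_\C$. So general tangent spaces of the above product and of $W_{\lambda'}$ span $\C^n$. The closure of the product is therefore a transversal component of $Z_{\lambda'}$.
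\end{proof}

\subsection{Meeting the tropical variety}
In this subsection $X\times W$ is a rotund product of dimension $n$, and $d=\dim X$.

\begin{prop}\label{prop:meet}
Every dense Zariski open $X^\circ\subset X$ contains a compact set with the following property: for each $x\in\R^n$ with $|x|\le1$, it has a point $z$ with $\Re z+x\in\Sigma(W)$.
\end{prop}

We use the perverse $t$-structure on algebraically constructible complexes. Thus $Q\in\pD^{\le c}$ means that $\dim\operatorname{supp}\mathcal H^iQ\le c-i$ for all $i$. Direct images under affine morphisms preserve $\pD^{\le c}$, and $Rf_!$ sends $\pD^{\le c}$ to $\pD^{\le c+e}$ if the fibres of $f$ have dimension at most $e$ \cite[4.1.1, 4.2.4]{BBD}. The next lemma is a variant of the Morse theory of logarithmic forms used in \cite{LMW}.

\begin{lem}\label{lem:morse}
Let $\xi\in\R^m$ have $\Q$-linearly independent entries, and put $h(a,w)=\Re a-\xi\cdot\Log w$ on $\C\times\T^m$. If $Q\in\pD^{\le c}$, then $H^i_c(\{h\le C\},Q)=0$ for all $i>c$ and all $C\in\R$.
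\end{lem}
\begin{proof}
Locally $h=\Re g$, where $g=a-\xi\cdot\log w$. If $dg$ vanishes on an algebraic curve, then so do its residues. By the assumption on $\xi$, each $w_i$ has no zeros or poles on the completed curve, so $w$ and then $a$ are constant, which is absurd. Hence $g$ has finitely many critical points on the strata of $Q$. At each of them the Morse group $(R\Gamma_{\{h\ge b\}}Q)_x$, where $b=h(x)$, is a stalk of the perverse vanishing cycles of $g$. So it lies in degrees at most $c$ \cite[\S\S8.6, 10.3]{KS}.

The complex $R\Gamma_c(\{h\le C\},Q)$ is an iterated extension of the Morse groups $(R\Gamma_{[b,\infty)}Rh_!Q)_b$ with $b\le C$. It remains to see that nothing comes from infinity, that is, that each of these equals $R\Gamma_c(h^{-1}(b),R\Gamma_{\{h\ge b\}}Q)$. Both sides are exact in $Q$ and compatible with proper direct images. By resolution of singularities we may therefore work on $P\setminus D_\infty$, where $P$ is smooth and projective, $a$ and the $w_i$ are morphisms $P\to\mathbb P^1$, and $D_\infty$ is the locus where $(a,w)\notin\C\times\T^m$. We may assume that $Q$ is a local system on the complement of a simple normal crossing divisor $D\supset D_\infty$, extended by zero.

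At a point of $D_\infty$, choose a local branch $\{x=0\}$ along which $a$ has a pole. If there is none, choose one along which some $w_i$ has a zero or pole. In both cases $x\partial_xg$ is bounded away from zero near the point. Using the fields $x\partial_x/(x\partial_xg)$ and a partition of unity, we get a real vector field near $D_\infty$ along which $h$ has derivative $1$. It is tangent to the strata and bounded in a logarithmic frame, so its flow does not reach $D_\infty$ in finite time. Thus $(h,Q)$ is a product over a small interval about $b$, outside a compact set. This gives the required equality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:meet}]
Let $V^\circ\subset X^\circ\times W$ be a smooth dense Zariski open set on which the $\omega_i$ are independent. Put $f=\Re z-\Log w$, fix $C\in\R$, and let
$$E=\{(v,\xi)\in V^\circ\times S^{n-1}:\xi\cdot f(v)\le C\}.$$
We first show that $H_c^{2n}(E)=0$.

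Fix $\xi\ne0$. After a change of coordinates in $\mathrm{GL}_n(\Z)$, its first $m$ entries are $\Q$-linearly independent and the others are zero. The projection $\pi\colon V^\circ\to\C^m\times\T^m$ has rank at least $m$ everywhere. Hence $P=R\pi_!\C[n]$ lies in $\pD^{\le n-m}$.

We now use the standard argument for the Radon transform \cite{Bry}. Let $B=\C\times(\C^m\setminus0)$, with coordinates $(a,\xi')$. Extend $P$ by zero to $\mathbb P^m\times\T^m$, and pull it back to a complex $P'\in\pD^{\le n+1}$ on $\mathbb P^m\times\T^m\times B$. Let $\iota$ be the inclusion of the divisor $\{\xi'\cdot z=az_0\}$, and let $q$ be the projection to $\T^m\times B$. The divisor is smooth over $\mathbb P^m\times\T^m$, so $\iota^!P'=\iota^*P'[-2]$. Its complement is affine over $\T^m\times B$. The localization triangle therefore gives a triangle
$$Q\longrightarrow Rq_*\iota_*\iota^*P'\longrightarrow Rq_*P'[2],\qquad Q\in\pD^{\le n}.$$
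Only countably many complexes $Q$ arise as $\xi$ varies. Let $F$ be a countable field over which the supports of all their cohomology sheaves are defined.

Restrict the triangle to $\xi'=\xi$. The middle term becomes the compactly supported direct image of $P$ under $(z,w)\mapsto(\xi\cdot z,w)$. The third term is pulled back from $\T^m$, so it has no compactly supported cohomology on $\{h\le C\}$, whose fibres over $\T^m$ are closed half-planes. If $\td_FF(\xi)\ge s+1$, the first term lies in $\pD^{\le n-s-1}$. By Lemma~\ref{lem:morse},
\begin{equation}\label{eq:vanish}
H^i_c(\{\xi\cdot f\le C\})=0\qquad\text{for }i>2n-1-s\text{ and all }C.
\end{equation}

The set $E$ is definable in the o-minimal structure $\R_{\exp}$. So $S^{n-1}$ is a finite union of definable sets, over each of which the fibres of $E$ are homeomorphic \cite{vdD}. Such a set of dimension $s$ contains a point with a positive multiple of transcendence degree at least $s+1$. By \eqref{eq:vanish}, the $i$-th compactly supported direct image of $\C_E$ on $S^{n-1}$ has support of dimension at most $2n-1-i$. The Leray spectral sequence gives $H_c^{2n}(E)=0$.

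It follows that there is a connected, relatively compact open set $O\subset V^\circ$ such that the pullback $\C=H^{2n}_c(O)\to H_c^{2n}(E|_O)$ is zero.

Extend a subdivision of $\Sigma(W)$ to a complete simplicial fan with rays $v_\alpha$. Define $r(\sum c_\alpha v_\alpha)=\sum\max(c_\alpha-C_1,0)v_\alpha$ on each cone. The map $r$ is continuous, $|r-\mathrm{id}|$ is bounded, and $r(\Log W)\subset\Sigma(W)$ if $C_1$ is large. Take $C\ge1+\sup|r-\mathrm{id}|$ above. Suppose that $|x|\le1$ and that $f'=\Re z+x-r(\Log w)$ has no zero on $O$. Then $E'=\{\xi\cdot f'\le0\}$ is a closed subset of $E|_O$ and a bundle of closed hemispheres over $O$. So $H_c^{2n}(O)\to H_c^{2n}(E')$ is an isomorphism which factors through the zero map. This is a contradiction, and the projection of $\overline O$ to $X^\circ$ is the desired compact set.
\end{proof}

Now suppose that $W=W_1\times\dots\times W_k$, and give $\Sigma(W)$ a product fan structure. The phrase ``for $\eps_k,\dots,\eps_1$ \textit{successively small}'' means: for all small enough $\eps_k>0$, then all small enough $\eps_{k-1}>0$, and so on.

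\begin{cor}\label{cor:local}
There are a facet $\sigma=\prod\sigma_j$, a polydisc $\Delta\subset\C^d$, a holomorphic section $\zeta\colon\Delta\to X^\circ$ of $A=\bigoplus A_{\sigma_j}$, and non-empty open boxes $U\subset\R^d$ and $\prod B_j\subset\R^n$ with $i\overline U\subset\Delta$, such that for $\eps_k,\dots,\eps_1$ successively small,
$$\Re\zeta(iy-Ax)+x\in\relint\sigma\qquad\text{for all }y\in U,\ x\in\textstyle\prod\eps_jB_j .$$
\end{cor}
\begin{proof}
Let $\mathcal R$ be the real closure of $\R(\eps_1,\dots,\eps_k)$, where $\eps_j>0$ is infinitesimal over $\R(\eps_{j+1},\dots,\eps_k)$. Let $F_0\subset\R$ be a countable real closed field such that $X$ and $X^\circ$ are defined over $F_0(i)$. The standard parts of the bounded points of a semialgebraic set over $\mathcal R$ form a semialgebraic set of no larger dimension \cite{Br}. If the former is defined over $F_0(\eps_1,\dots,\eps_k)$, then the latter is defined over $F_0$.

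Take $v\in\R^n$ generic over $F_0$, and put $x=(\eps_jv^{(j)})_j$. For each cone $\sigma$, let $M_\sigma$ be the set of bounded $z\in X(\mathcal R(i))$ with $\Re z+x\in\relint\sigma$. By Proposition~\ref{prop:meet} and the Tarski principle, $\bigcup_\sigma\st M_\sigma$ meets every dense Zariski open subset of $X$. Choose $\sigma$ with $\st M_\sigma$ Zariski dense. Let $c\ge d$ be its codimension, and let $r\le d$ be the dimension of $X'=\overline{A_\sigma X}$. Since $A_\sigma x$ is generic over $F_0$, the set of $z'\in X'$ with $\Re z'=-A_\sigma x$ has real dimension at most $2r-c$. Its standard part is Zariski dense in $X'$, so it has real dimension at least $r$. Hence $r=c=d$. Thus $\sigma$ is a facet, and $A(\st M_\sigma)$ has interior in $i\R^d$.

Choose $z\in M_\sigma$ with $A\st z=iy_0$ and $y_0$ generic over $F_0(v)$. Let $\zeta$ be the section of $A$ through $\st z$ on a small rational polydisc. The pairs $(y,v')$ for which the required inclusion holds, with $x=(\eps_jv'^{(j)})_j$, form a semialgebraic set over $F_0(\eps_1,\dots,\eps_k)$. It contains a point infinitely close to $(y_0,v)$. The generic point $(y_0,v)$ is not in the standard part of its boundary. So it contains a standard box about $(y_0,v)$, which is the assertion.
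\end{proof}

\subsection{Setting up the lifting}
Let $V$ be as in Theorem~\ref{thm:main}, with $X$ and $W$ as in Definition~\ref{defn:fibrewise}. Then $d=\dim X\ge1$ is the codimension of $W$. By Proposition~\ref{prop:cone}, after a change of coordinates there are positive weights $\lambda$ and a component $X_\infty$ of $X_\lambda$ such that $X_\infty\times W_\lambda$ is rotund. Suppose that level $j$ has $n_j$ coordinates and weight $\lambda_{(j)}$. Let $d_j$ be the codimension of $W_j$, and put $e_j=d-d_1-\dots-d_j$. Superscripts $(j)$ denote components of level $j$, and $\Z^{\le j}\subset\Z^n$ is the lattice of the first $j$ levels.

Apply Corollary~\ref{cor:local} to $X_\infty\times W_\lambda$, and let $t=(t^{(1)},\dots,t^{(k)})$ be the coordinates on $\Delta$. Consider the normalization of the total space of the family $R^{-\lambda}X$. At a general point above $X_\infty$, the function $Az$ and a root of $1/R$ are local coordinates. So, after shrinking $X^\circ$, $\Delta$ and $U$, we have a convergent Puiseux family $z(t)=z(t,R)\in X$ with
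$$A\big(R^{-\lambda}z(t)\big)=t,\qquad R^{-\lambda}z(t)\to\zeta(t)\ \text{ uniformly on }\Delta\text{ as }R\to\infty .$$

We work in an $\aleph_1$-saturated nonstandard extension ${}^*\C$ and fix a positive infinite $R$. The symbols $O(\cdot)$, $o(\cdot)$, $\ll$ and $\st$ refer to finite and infinitesimal ratios and to standard parts. Null sets for an internal measure of finite mass are understood in the sense of Loeb. Put
$$R_0=\log R,\qquad R_j=R^{\lambda_{(j)}},\qquad R_{k+1}=R_k^2,\qquad\Pi_j=R_1^{d_1}\cdots R_j^{d_j}.$$
Choose a countable subfield of $\C$ over which all our varieties are defined. Let $F\subset{}^*\C$ be the algebraic closure of the field generated by it and $R$. Then $\log|c|=O(R_0)$ for $c\in F^*$. From now on, regular and rational functions have coefficients in $F$.

Let $V_j$ be the closure of the image of $V$ in $X\times\T^{n_1+\dots+n_j}$, and let $K_j=F(V_j)$. The generic fibre of $V_j\to V_{j-1}$ has codimension $d_j$ and tropical variety $\Sigma_j=\Sigma(W_j)$. Let $\cD_j$ be the space of $F$-derivations of $K_j$ that are exponential for the first $j$ levels. It has dimension $e_j$, since the $\omega_i$ are independent on $V$. Perfect rotundity, beyond the equality $\dim V=n$, is used only in the next lemma.

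\begin{lem}\label{lem:perfect}
If $b\notin\Z^{\le j}$ and $c\in K_j^*$, then $\partial c+c\,\partial z_b\ne0$ for some $\partial\in\cD_j$.
\end{lem}
\begin{proof}
Suppose not. Apply Lemma~\ref{lem:ax} to $K_j$, with the pairs $(z_i,w_i)$ of the first $j$ levels and the additional pair $(z_b,1/c)$. We get a non-zero $\Lambda_0\subset\Z^{\le j}\oplus\Z b$ with $\delta(\Lambda_0)\le-1$. Replacing $1/c$ by $w^b$ raises the transcendence degree by at most one, so $\dim V_{\Lambda_0}\le\rk\Lambda_0$. Hence $\rk\Lambda_0=n$. Then $\Z^{\le j}$ has rank $n-1$, and $\cD_j$ kills $z$, so $e_j=0$ and $\dim V_j=n-1$. This contradicts perfect rotundity if $n\ge2$, and contradicts $d\ge1$ if $n=1$.
\end{proof}

Let $Y_j$ be the set of $t\in{}^*\Delta$ such that $z(t)$, together with the first $j$ levels of $\exp z(t)$, is a point of $V_j$. We evaluate functions on $V_j$ at this point. Every regular function $h$ on $V_j$ satisfies $\log|h|\le O(R_j)$ on $Y_j$. Call $t\in Y_j$ \textit{generic} if $\log|h(t)|=O(R_j)$ for every non-zero such $h$. Finally, put
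$$\Theta_l=\bigwedge_{a=1}^{d_l}dd^c\max(\Re t^{(l)}_a,0).$$

\begin{prop}\label{prop:lift}
Let $0\le j\le k$, and let $f\ne0$ be regular on $V_j$. There are non-zero regular functions $f_l$ on $V_l$ and numbers $R_l\ll\rho_l\ll R_{l+1}$, for $0\le l\le j$, such that $f$ divides $f_j$ and the following holds. Put
$$y=\sum_{l\le j}\rho_l^{-1}\log|f_l|,\qquad Y=\{t\in Y_j:y>-1\}.$$
\begin{enumerate}[\upshape(a)]
\item The set $Y$ is a manifold of dimension $e_j$. Its volume is $O(\Pi_j)$ over compact subsets of $\Delta$, and almost every point is generic for the volume divided by $\Pi_j$.
\item The current $S_j=\st([Y]/\Pi_j)$ on $\Delta$ is closed.
\item For $\eps_k,\dots,\eps_{j+1}$ successively small, we have $S_j\ge\Theta_1\wedge\dots\wedge\Theta_j$ on
$$G_j=\{t\in\Delta:\Im t\in U,\ \Re t^{(l)}\in-\eps_lA_{\sigma_l}B_l\text{ for all }l>j\}.$$
\end{enumerate}
\end{prop}

Each summand of $y$ is at most $o(1)$ on $Y_j$, and is infinitesimal at generic points. So $Y$ contains all generic points, $\log|f|=o(R_{j+1})$ on $Y$, and $(t,y)\colon Y\to\Delta\times(-1,1)$ is proper.

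For $j=0$ the proposition holds with $S_0=[\Delta]$. Indeed, a non-zero regular function on $X$ takes the form $R^a(h_0(t)+o(1))$ with $h_0\not\equiv0$.

\subsection{The inductive step}
Assume Proposition~\ref{prop:lift} for $j-1$. Write $\rho=R_j$, $K=K_{j-1}$, $e=e_{j-1}$ and $p=n_j-d_j$. By Lemma~\ref{lem:perfect}, $e\ge1$. Let
$$\cO=\{a\in{}^*\C:\log|a|\le\eps\rho\text{ for all standard }\eps>0\}.$$
This is a valuation ring; let $\fm$ be its maximal ideal. At a generic point of $Y_{j-1}$ all non-zero elements of $K$ are units, so $K$ embeds in the residue field.

We first record the setting for Newton's method. Let $x$ be a ${}^*\C$-point of an $F$-variety that lies on no proper $F$-subvariety. Call $x$ \textit{monomial} if the function field has a transcendence basis $h_1,\dots,h_s$ consisting of units at $x$ whose residues are algebraically independent over $F$, and of elements whose valuations at $x$ are linearly independent over $\Q$.

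\begin{lem}\label{lem:nbhd}
A monomial point $x$ has a neighbourhood $\cN(x)$ which $(h_a)$ maps biholomorphically onto $\prod_ah_a(x)(1+\fm)$. Every non-zero rational function $h$ is holomorphic there, with $h/h(x)\in1+\fm$. All derivatives of $h/h(x)$ with respect to the $\log h_a$ lie in $\cO$.
\end{lem}
\begin{proof}
A non-zero polynomial in the $h_a(x)$ has the valuation of its largest term. It is therefore constant up to $1+\fm$ on the polydisc of relative radius $e^{-\eps\rho}$, for each standard $\eps>0$. So this polydisc avoids every proper $F$-subvariety, and the variety is a trivial covering over it. Let $\cN(x)$ be the union of the sheets through $x$ as $\eps$ varies. By the Newton polygon of the minimal polynomial of $h$, the function $\st(\rho^{-1}\log|h|)$ takes finitely many values on each sheet. By connectedness it is constant. The remaining assertions follow from Cauchy's estimates, since $\eps$ is arbitrary.
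\end{proof}

By Newton's method, a holomorphic map on $\fm^s$ with first and second derivatives in $\cO$ and with unit Jacobian is a bijection onto a coset of $\fm^s$.

\subsubsection*{The total space}
Choose a regular $f\ne0$ on $V_{j-1}$ with the following properties over $\{f\ne0\}$. The map $V_j\to V_{j-1}$ is flat. There are $p$ monomials $w^B$ in $w^{(j)}$ that make $V_j$ finite over $V_{j-1}\times\T^p$. A tropical basis of the generic fibre has units as coefficients. Let $y$ and $Y$ be given by the induction hypothesis for this $f$, and put $M=Y\times_{V_{j-1}}V_j$.

Then $M$ has pure dimension $e+p$, and $\rho^{-1}\Log w^{(j)}$ is infinitely close to $\Sigma_j$ on $M$. The map
$$\mathbf y=(t,\ y,\ \rho^{-1}\Log w^B)\colon M\to\Delta\times(-1,1)\times\R^p$$
is proper, and its real components are pluriharmonic. All estimates below are over standard compact subsets of the target, which may be enlarged finitely many times. On such sets $\rho^{-1}\Log w^{(j)}$ is bounded. Put $\Omega=dd^c|\mathbf y|^2$. We apply Lemma~\ref{lem:cln} with $\varrho$ a multiple of $|\mathbf y-\mathbf y_0|^2$, for finitely many $\mathbf y_0$.

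The coordinate $y$ contributes a negligible amount to the volume. Indeed, let $\beta=dd^c|t|^2$, let $\chi(t)\ge0$ be a test function, and let $\gamma$ be a smooth convex function that vanishes near $-1$. By (a) and (b) for $j-1$,
$$\st\frac1{\Pi_{j-1}}\int_Y\chi\,dd^c\gamma(y)\wedge\beta^{e-1}=\gamma(0)\,\langle S_{j-1},dd^c\chi\wedge\beta^{e-1}\rangle=0.$$
Since $dd^cy^2$ has rank at most one, it follows that $\Omega^{e+p}$ has mass $O(\mathsf v)$, where $\mathsf v=\Pi_{j-1}\rho^{-p}$. It also follows that null subsets of $Y$ have null preimages for $\Omega^{e+p}/\mathsf v$.

Call a measure on $M$ \textit{admissible} if it has the form $\mathsf v^{-1}\bigwedge dd^c\psi_i$, where the $\psi_i$ are continuous psh functions of size $O(1)$. Such a measure has finite mass by \eqref{eq:cln}. Moreover,
\begin{equation}\label{eq:base}
\text{for every admissible measure, almost every point lies over a generic }t\in Y.
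\end{equation}
To see this, let $h\ne0$ be regular on $V_{j-1}$ and let $\rho'\gg R_{j-1}$. The psh function $\max(\log|h|/\rho',-1)$ is at most $o(1)$, and it is infinitesimal almost everywhere for the volume. By \eqref{eq:cln}, it is infinitesimal almost everywhere for the admissible measure. Since $\rho'$ is arbitrary, \eqref{eq:base} follows by overspill. The same argument applies on $Y$ itself.

\subsubsection*{Exponential polynomials are rarely small}
We evaluate elements of $K[(w^{(j)})^{\pm1}]$ at $t\in Y$ by putting $w^{(j)}=\exp z^{(j)}(t)$. The derivations in $\cD_{j-1}$ extend to this ring by $\partial w^b=w^b\partial z_b$, and they then act as differentiation along $Y$.

\begin{lem}\label{lem:small}
Let $P\in K[(w^{(j)})^{\pm1}]$ be non-zero. At almost every $t\in Y$, the value $P(t)$ has the valuation of the largest term of $P$.
\end{lem}
\begin{proof}
We first show that, almost everywhere, $P(t)\in\fm$ implies $\partial P(t)\in\fm$ for all $\partial\in\cD_{j-1}$. We may clear denominators, so that $P$ is holomorphic on $Y$. For standard $\eps>0$, the function $\psi=\rho^{-1}\log(|P|^2+e^{-2\eps\rho})$ is psh and of size $O(1)$. Where $|P|\le e^{-\eps\rho}$, the trace of $dd^c\psi$ is at least a constant times $\rho^{-1}e^{2\eps\rho}|dP|^2$. By \eqref{eq:cln}, $|dP|\in\fm$ almost everywhere on that set. This suffices, because $\partial t\in\cO^d$ at generic points.

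Now use induction on the number of terms. Suppose that the lemma fails on a set of positive measure. Shrinking the set and dividing by a term, we may assume that $1$ is a largest term, that another term $cw^b$ is a unit, and that $P(t)\in\fm$. By Lemma~\ref{lem:perfect}, some $\partial\in\cD_{j-1}$ does not kill $cw^b$. Then $\partial P$ has fewer terms, one of them is a unit, and $\partial P(t)\in\fm$ almost everywhere on the set. This contradicts the induction hypothesis.
\end{proof}

\subsubsection*{Overdetermined systems are rarely almost satisfied}
Let $J\colon\C^d\to\C^{e_j}$ be a linear surjection defined over $\Q(i)$, and write $t_J=J(t)$. Let $|dt_J|^2$ be the pullback of the volume form. Assume that the $dt_J$ and the $\omega_i$ of the first $j-1$ levels are independent on $V_{j-1}$.

For generic $t\in Y$, let $\Lambda_t$ be the group of $b\in\Z^{\le j}$ with $\exp z_b(t)\in\cO^*$. It contains $\Z^{\le j-1}$. For $\Lambda\subset\Lambda_t$, let $\delta_t(\Lambda)$ be the transcendence degree over $F(t_J)$ of the residues of $z_b(t)$ and $\exp z_b(t)$, for $b\in\Lambda$, minus $\rk\Lambda$. Call $t$ \textit{exceptional} if $\delta_t(\Lambda)<0$ for some $\Lambda\subset\Lambda_t$.

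The next lemma is the main estimate. Auxiliary polynomials that vanish to high order along an exponential flow are used in a similar way by Yamanoi \cite{Ya}, for entire curves.

\begin{lem}\label{lem:exceptional}
The points over exceptional $t$ form a null set for every admissible measure of the form $\nu=\mathsf v^{-1}\bigwedge_{i=1}^{n_j}dd^c\psi_i\wedge|dt_J|^2$.
\end{lem}
\begin{proof}
\textit{Step 1: a minimal subsystem.} For exceptional $t$, choose $\Lambda$ of minimal rank with $\delta_t(\Lambda)<0$. Put $\Lambda^-=\Lambda\cap\Z^{\le j-1}$, and complete a basis of $\Lambda^-$ to one of $\Lambda$ by $b_1,\dots,b_q$. Let $K'\subset K$ be generated over $F(t_J)$ by the $z_b$ with $b\in\Lambda$ and the $w^b$ with $b\in\Lambda^-$. Let $Z\subset\T^q$ be the locus over $K'$ of the residues of $E_i=\exp z_{b_i}(t)$. There are countably many possibilities for $(\Lambda,Z)$, so we may fix one.

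The $F(t_J)$-derivations of $K'$ that are exponential for $\Lambda^-$ form a space of dimension $r=\td_{F(t_J)}K'-\rk\Lambda^-$, by the assumption on $J$. Choose $s_1,\dots,s_r$ among the $z_b$ so that this space has a dual basis $\partial_1,\dots,\partial_r$. Extend these commuting derivations to $K'[E_1,\dots,E_q]$ by $\partial E_i=E_i\partial z_{b_i}$. The inequality $\delta_t(\Lambda)<0$ says that
\begin{equation}\label{eq:over}
r+\dim Z<q .
\end{equation}
By Lemma~\ref{lem:ax} and the minimality of $\Lambda$, the field $K'(Z)$ has no non-zero $F(t_J)$-derivation that is exponential for $\Lambda$. Hence there are $Q_1,\dots,Q_r\in I(Z)$ with $\det(\partial_aQ_b)\notin I(Z)$. Extend them to a finite generating set of $I(Z)$. Here and below we clear denominators, so that all coefficients are regular on the affine model of $K'$ given by its generators.

Fix a standard $0<\eps<1$. Let $\mathcal E$ be any internal Borel set of exceptional points of type $(\Lambda,Z)$ at which all the generators have absolute value at most $e^{-\eps\rho}$. It suffices to show that the preimage of $\mathcal E$ has infinitesimal measure.

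\smallskip
\textit{Step 2: an auxiliary polynomial.} We seek a non-zero $P\in K'[E]$ of degree at most $D$ with $\partial^\alpha P\in I(Z)$ for all $|\alpha|<m$. By the Leibniz rule, the conditions of each order are $K'$-linear once those of lower order hold. There are $O(m^rD^{\dim Z})$ conditions and $\binom{D+q}q$ unknowns. By \eqref{eq:over}, we can find such $P$ with $D$ and $m\ge4$ standard and with $D/m$ as small as we please. Put $\eta=\eps/m$.

Define the following functions on $Y$:
\begin{align*}
u&=\rho^{-1}\max_{a\le r}\log|Q_a|,& u_0&=C_0\,\rho^{-1}\max_i|\Re z_{b_i}|,\\
\varphi_0&=\rho^{-1}\max_\alpha\log|E^\alpha|,& g&=\varphi_0-\max(\rho^{-1}\log|P|,\ \varphi_0-1).
\end{align*}
Here $u=-\infty$ if $r=0$, the standard constant $C_0$ is chosen so that $u\le u_0+o(1)$, and $E^\alpha$ runs over the monomials of $P$. We have $-o(1)\le g\le1$, and $g$ is a difference of psh functions of size $O(D)$. By Lemma~\ref{lem:small}, $g$ is infinitesimal almost everywhere on $Y$.

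Let $t\in\mathcal E$, and consider the slice of $Y$ on which $t_J$ has the same value as at $t$. We claim that
\begin{equation}\label{eq:tube}
u_0\le\eta/2\quad\text{and}\quad g\ge\eps/2
\end{equation}
on the whole component of $\{u<-\eta\}$ through $t$ in this slice.

The image $t'$ of $t$ in the affine model of $K'$ is a monomial point. Let $\mathcal S\subset\cN(t')$ be the subset on which $t_J$ is fixed and $w^b=\exp z_b$ for $b\in\Lambda^-$. By Lemma~\ref{lem:nbhd} and Newton's method, $s=(s_a)$ identifies $\mathcal S$ with $s(t)+\fm^r$, and $(Q_a)$ identifies it with $\fm^r$. So $\mathcal S\cap\{u\le-\eta\}$ is compact, and it is open in the subset of the affine model defined by the same equations and inequality. The component in question therefore maps into it.

On this set the $E_i$ are units, so $u_0$ and $\varphi_0$ are infinitesimal. Also $|s-s(t)|\le e^{-\eta\rho+o(\rho)}$. The derivatives of $P$ at $t$ of order less than $m$ are at most $e^{-\eps\rho+o(\rho)}$, and those of order $m$ lie in $\cO$ throughout $\mathcal S$. Since $m\eta=\eps$, Taylor's formula gives $|P|\le e^{-\eps\rho+o(\rho)}$. This proves \eqref{eq:tube}.

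\smallskip
\textit{Step 3: the mass of these components.} Work on a slice of $M$ on which $t_J$ is fixed. For almost every value of $t_J$, it is empty or has pure dimension $n_j$. Let $\mathcal U$ be the union of the components of $\{u<-\eta\}$ in the slice on which \eqref{eq:tube} holds. Put
$$\psi=\max(u,u_0-2\eta),\qquad\psi'=\max(u,u_0-\eps).$$
Below, $C$ denotes standard constants independent of $m$ and $D$, and $C_m$ denotes standard constants that may depend on them. Call a mass \textit{small} if it is at most
\begin{equation}\label{eq:smallmass}
C\,\frac Dm\int\Omega^{n_j}+C_m\int|g|\,\Omega^{n_j},
\end{equation}
where the integrals are over the slice and over a larger compact set of values of $\mathbf y$.

Smoothing the convex function that defines $u_0$ gives a psh function $u_1$ with $|\psi-u_1|\le3\eta$ and $dd^cu_1\le C_m\Omega$. Let $\chi(\mathbf y)\ge0$ be a test function. We apply \eqref{eq:lip} to $\chi g$ in order to replace $\psi$ by $u_1$. For $0\le a\le n_j$ this gives
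$$\int\chi g\,(dd^c\psi)^a\wedge\Omega^{n_j-a}\le CD\eta\int\Omega^{n_j}+C_m\int|g|\,\Omega^{n_j}.$$
By \eqref{eq:tube}, the mass of $(dd^c\psi)^a\wedge\Omega^{n_j-a}$ on $\mathcal U$ is small.

On $\mathcal U$ we have $\psi=\psi'=u$ wherever $u>-3\eta/2$. So $\psi'-\psi$ vanishes near the boundary of $\mathcal U$, and for closed positive $S$,
$$\int_{\mathcal U}\chi\,dd^c(\psi'-\psi)\wedge S=\int_{\mathcal U}(\psi'-\psi)\,dd^c\chi\wedge S.$$
Thus a factor $dd^c\psi'$ can be replaced by $dd^c\psi+C\Omega$. By induction on the number of factors $dd^c\psi'$, all mixed products of $dd^c\psi'$, $dd^c\psi$ and $\Omega$ have small mass on $\mathcal U$.

Finally, apply \eqref{eq:cln} on the space $\mathcal U$, with $\varphi=-1$ and
$$\varrho=2(1+\psi'/\eps)+C|\mathbf y-\mathbf y_0|^2.$$
The set $\{\varrho\le1\}$ is compact, because $u\le-\eps/2<-\eta$ on it. The points over $\mathcal E$ lie in $\mathcal U$ by Step 2, and $1+\psi'/\eps$ is infinitesimal at them. Letting $\mathbf y_0$ run through a finite set, we conclude that the points over $\mathcal E$ have small mass for $\bigwedge dd^c\psi_i$.

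Now integrate \eqref{eq:smallmass} over $t_J$ and divide by $\mathsf v$. The $\nu$-measure of the preimage of $\mathcal E$ is at most $CD/m+o(1)$. As $D/m$ is arbitrarily small, the lemma follows.
\end{proof}

\subsubsection*{From approximate to exact solutions}
Put $\theta_i=w_i\exp(-z_i)$, and let $\Xi_J=(\theta^{(1)},\dots,\theta^{(j)},t_J)$ on $V_j$. This map has $\dim V_j$ components. Call $x\in V_j$ \textit{$J$-regular} if it is monomial, if $\log|h(x)|=O(\rho)$ for all $h\in K_j^*$, and if the $\omega_i$ and the $dt_J$ have unit determinant with respect to the forms $d\log h_a$. In that case all points of $\cN(x)$ are $J$-regular. By Newton's method, $\Xi_J$ maps $\cN(x)$ bijectively onto the product of the sets $\theta_i(x)(1+\fm)$ and $t_J(x)+\fm^{e_j}$.

\begin{lem}\label{lem:regular}
Suppose that $x\in M$ lies over a generic, non-exceptional $t$, and that all entries of $\theta^{(j)}(x)$ lie in $1+\fm$. Then $x$ is $J$-regular.
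\end{lem}
\begin{proof}
For $b\in\Lambda_t$, the elements $w^b(x)$ and $\exp z_b(t)$ have the same residue. Let $L$ be the field generated over $K$ by these residues. By Lemma~\ref{lem:ax}, the forms $d\log w^b-dz_b$, for $b$ in a basis of $\Lambda_t$, are independent in $\Omega_{L/F(t_J)}$. So $\td_FL\ge e_j+\rk\Lambda_t$. The monomials $w^b(x)$, for $b$ in a basis of a complement of $\Lambda_t$ in $\Z^{\le j}$, have independent valuations. Together with lifts of a transcendence basis of $L$, they give at least $\dim V_j$ algebraically independent elements. Hence equality holds and $x$ is monomial.

Every valuation at $x$ is a rational combination of those of the monomials, so $\log|h(x)|=O(\rho)$ for $h\in K_j^*$. Modulo $\fm$, the matrix of the $\omega_i$ and the $dt_J$ is block triangular. One diagonal block expresses a basis of $\Omega_{L/F}$, and the other, which belongs to the complementary monomials, is the identity. So the determinant is a unit.
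\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $\Gamma=\prod_i\{|c_i-a|=r_i\}\subset\T^{n_j}$ be a product of circles. By the Poincar\'e--Lelong formula, the average over $c\in\Gamma$ of the currents $[\theta^{(j)}=c]$ on $M$, divided by $\Pi_j=\rho^{n_j}\mathsf v$, is
$$\mathsf v^{-1}\bigwedge_{i=1}^{n_j}dd^c\psi_i,\qquad\psi_i=\rho^{-1}\log\max(|\theta^{(j)}_i-a|,r_i).$$
Multiply it by a test function of $y$ equal to $1$ on $[-\frac45,\frac45]$, push it forward to $\Delta$, and take the standard part. We call the result $T_x$ when $a=0$ and $r_i=e^{\rho x_i}$, and $T^\eta$ when $a=1$ and $r_i=e^{-\rho\eta}$. Here $x\in\R^{n_j}$ and $\eta>0$ are standard.

By \eqref{eq:base}, $y$ is infinitesimal almost everywhere for these currents, so $T_x$ and $T^\eta$ are closed. The two systems of potentials differ by at most $|x|+\eta+o(1)$. So \eqref{eq:lip} shows that, for each test form $\alpha$,
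\begin{equation}\label{eq:compare}
|\langle T_x-T^\eta,\alpha\rangle|\le C_\alpha(|x|+\eta)\qquad(|x|,\eta\le1).
\end{equation}

\smallskip
\textit{Proof of (a) and (b).} Choose finitely many $J$, including the coordinate projections, such that the forms $|dt_J|^2$ span the constant $(e_j,e_j)$-forms. If $\Xi_J$ is not generically \'etale, then $|dt_J|^2$ vanishes on the general fibres of $(\theta^{(1)},\dots,\theta^{(j)})$, and we discard $J$. Let $f_j$ be a non-zero multiple of the function prescribed in the proposition and of $f_0\cdots f_{j-1}$. We choose it to vanish wherever $V_j$ is singular or one of the remaining $\Xi_J$ is not \'etale. Put
$$Y^N=\{t\in Y_j:y>-3/4,\ \log|f_j|>-N\rho\}.$$

Fix $J$ and $\eta$, and let $\Gamma$ be the torus that defines $T^\eta$. The measure underlying $T^\eta\wedge|dt_J|^2$ counts the points of $M$ with $\theta^{(j)}=c$ and given $t_J$, and integrates the count over $c\in\Gamma$ and $t_J$. Call these points \textit{approximate solutions}. The measure $[Y^N]\wedge|dt_J|^2$ is obtained in the same way from \textit{exact solutions}, for which $c=1$. We divide both by $\Pi_j$.

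Lift the segment from $c$ to $1$ through the local isomorphism $\Xi_J$, keeping the other components of $\Xi_J$ fixed. By uniqueness of lifts, this gives an internal, measure-preserving partial bijection between approximate solutions and pairs consisting of a point of $\Gamma$ and an exact solution. It has the following properties.
\begin{enumerate}[(i)]
\item It is defined, in both directions, at every $J$-regular point. It keeps such a point inside its neighbourhood $\cN$.
\item Almost every approximate solution is $J$-regular. This follows from \eqref{eq:base} and Lemmas~\ref{lem:exceptional} and \ref{lem:regular}.
\item If $N$ is standard and $\eta$ is large in terms of $N$, then it is defined at all points of $Y^N$, and it changes $t$ and $y$ infinitesimally. Indeed, the vector fields dual to the $\omega_i$ and the $dt_J$ have a power of $f_j$ as denominator, so they have size $e^{O(N\rho)}$ where $\log|f_j|>-2N\rho$.
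\end{enumerate}
By (ii) and (iii), almost every point of $Y^N$ is $J$-regular for the measure $|dt_J|^2/\Pi_j$. The $J$-regular exact solutions are generic points of $Y_j$, so each lies in some $Y^N$ with $N$ standard. By (i) and (ii), applied to every $J$, the currents $\st([Y^N]/\Pi_j)$ therefore increase to $T^\eta$ as the standard number $N$ tends to infinity. In particular, $T^\eta$ does not depend on $\eta$.

By saturation, there is an infinite $N$ with $N\rho\ll R_{j+1}$ such that the complement in $Y^N$ of the union of the standard $Y^{N'}$ is null. Put $\rho_j=N\rho/2$, and replace each earlier $\rho_l$ by $\rho_l/2$. The resulting set $Y$ at stage $j$ is contained in $Y^N$ and contains all generic points. This proves (a) and (b), with $S_j=T^\eta$. By \eqref{eq:compare},
\begin{equation}\label{eq:limit}
S_j=\lim_{x\to0}T_x .
\end{equation}

\smallskip
\textit{Proof of (c).} Let $\Theta^x_j$ be $\Theta_j$ with $t^{(j)}$ replaced by $t^{(j)}+A_{\sigma_j}x$. We claim that
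\begin{equation}\label{eq:facet}
T_x\ge S_{j-1}\wedge\Theta_j^x\qquad\text{near every }t_0\text{ with }\Re\zeta^{(j)}(t_0)+x\in\relint\sigma_j .
\end{equation}
The average defining $T_x$ does not depend on the basis of $\Z^{n_j}$. So we may take coordinates $w^{(j)}=(w',w'')$ in which $w'$ consists of the monomials given by $A_{\sigma_j}$. Let $M'\subset M$ be the set where $\rho^{-1}\Log w^{(j)}$ lies in a small standard box about $\Re\zeta^{(j)}(t_0)+x$. Near $t_0$, the current underlying $T_x$ is supported well inside $M'$.

On $M'$ the vector $\rho^{-1}\Log w'$ is infinitesimal. By \eqref{eq:lip}, we may therefore replace the first $d_j$ potentials by functions of $t$ whose Monge--Amp\`ere product is $\Theta_j^x$. For the same reason, each fibre of $M'\to Y$ maps properly by $w''$ to a product of annuli of the same dimension $p$. If $t$ is generic, this fibre is non-empty by the fundamental theorem of tropical geometry \cite[Theorem 3.2.3]{MS} over $({}^*\C,\cO)$, so the map is finite and surjective. The last $p$ factors count its preimages, averaged over a compact torus. Integrating them out gives \eqref{eq:facet}, since the non-generic $t$ form a null set.

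Now take $\eps_k,\dots,\eps_j$ successively small and $x\in\eps_jB_j$. Let $t_0\in G_j$ lie in the support of $\Theta_1\wedge\dots\wedge\Theta_{j-1}\wedge\Theta_j^x$. Then $t_0\in G_{j-1}$. Letting $\eps_1,\dots,\eps_{j-1}$ tend to zero in Corollary~\ref{cor:local}, we get $\Re\zeta^{(j)}(t_0)+x\in\sigma_j$. This remains true when $x$ moves slightly along $\Lin(\sigma_j)=\ker A_{\sigma_j}$, so the point lies in $\relint\sigma_j$. By \eqref{eq:facet} and (c) for $j-1$,
$$T_x\ge\Theta_1\wedge\dots\wedge\Theta_{j-1}\wedge\Theta_j^x\qquad\text{on }G_j .$$
Let $\eps_j\to0$ and use \eqref{eq:limit}. This proves (c).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V'\subsetneq V$ be Zariski closed, and choose $F$ so that $V'$ is defined over it. By Proposition~\ref{prop:lift}(c) with $j=k$, the measure $S_k$ dominates a positive multiple of Lebesgue measure on $iU$. So $S_k\ne0$, and by (a) the set $Y_k$ has a generic point $t$. Then $(z(t),\exp z(t))$ is a ${}^*\C$-point of $V\setminus V'$. By transfer, $V\setminus V'$ has an exponential point over $\C$.
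\end{proof}

We finish with the application, which needs neither freeness nor perfect rotundity.

\begin{cor}\label{cor:translates}
Let $V\subset\C^n\times\T^n$ be fibrewise rotund of dimension $n$. Then the complement of the image of the map $\theta\colon V\to\T^n$, $(z,w)\mapsto w\exp(-z)$, is contained in a countable union of locally closed complex submanifolds of positive codimension.
\end{cor}
\begin{proof}
Suppose first that $V$ is perfectly rotund. If it is free, then $\theta$ is surjective, by Theorem~\ref{thm:main} applied to the translates of $V$. If it is not free, then $n=1$ and $V$ is $\{a\}\times\C^*$ or $\C\times\{b\}$, so $\theta$ is again surjective.

Otherwise, choose a saturated $\Lambda$ of maximal rank subject to $0<\rk\Lambda<n$ and $\dim V_\Lambda=\rk\Lambda$. The variety $V_\Lambda$ is fibrewise rotund. Write $z_\Lambda$ and $w^\Lambda$ for its coordinates. By fibrewise rotundity of $V$ and the equality $\dim V_\Lambda=\rk\Lambda$, the tuple $w^\Lambda$ has the same transcendence degree over $\C(z)$ as over $\C(z_\Lambda)$. So $z$ and $w^\Lambda$ are independent over $\C(z_\Lambda)$. Subtract the equality for $\Lambda$ in Definition~\ref{defn:fibrewise} from the inequalities for the groups containing $\Lambda$. This shows that the components of a very general fibre of $V\to V_\Lambda$ are fibrewise rotund. They are perfectly rotund by the maximality of $\Lambda$.

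By the first case, the image of $\theta$ therefore contains every $c$ whose projection $c^\Lambda$ is the image of a very general point of $V_\Lambda$. The other values $c^\Lambda$ are either omitted on $V_\Lambda$, or lie in the image of a countable union of proper subvarieties of $V_\Lambda$. The first set is of the required form by induction on $n$, and the second by dimension.
\end{proof}

\end{document}
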